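\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Amenable groups need not be quasi-isometric\\ to Liouville graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an amenable group such that every bounded degree graph quasi-isometric to it has non-constant bounded harmonic functions and a random walk of positive speed. We also prove that the lamplighter graphs of grids behave in the opposite way: an arbitrarily small change of their conductances makes all bounded harmonic functions constant.
\end{abstract}

\section{Introduction}

A graph, or a random walk, is called \emph{Liouville} if all its bounded harmonic functions are constant. By a theorem of Kaimanovich and Vershik \cite{KV} and Rosenblatt \cite{Ros}, conjectured by Furstenberg, a countable group is amenable if and only if it carries an irreducible, translation invariant random walk that is Liouville. This walk may have to make very long steps. On the lamplighter group of $\Z^d$, $d\ge 3$, its step distribution cannot be finitely supported \cite{KV}, and cannot even have finite entropy \cite{Ersch}.

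Instead of allowing long steps, one can keep the steps short and give up translation invariance: one may put bounded conductances on a Cayley graph, or replace it by any quasi-isometric graph of bounded degree. T.~Lyons \cite{Lyons} discovered that such changes can affect the Liouville property of a graph; see also \cite{Ben,BS}. They can affect the positivity of the speed as well, as observed by Benjamini and Revelle \cite{BR} in their study of instabilities on lamplighter groups. Benjamini and Kozma \cite{BK} conjectured an analogue of one half of the above theorem, namely that no non-amenable Cayley graph is quasi-isometric to a Liouville graph. The present paper is about the other half. Can every amenable Cayley graph be made Liouville by a quasi-isometry?

The classical obstruction is a non-constant harmonic function of finite Dirichlet energy. The existence of such a function is invariant under quasi-isometries, and it rules out the Liouville property \cite{Soardi}. But amenable Cayley graphs have no such functions \cite{MS}, and neither do lamplighter graphs with finite lamps, whatever the base, by a theorem of Georgakopoulos \cite{Geo}; see \cite{Gou} for $p$-energy. Similarly, anchored expansion is a quasi-isometry invariant condition that implies positive speed \cite{Virag}, but no amenable Cayley graph satisfies it. We show that the answer to our question is negative nevertheless. By a \emph{network} we mean a connected graph of bounded degree with conductances bounded away from $0$ and $\infty$; this includes unweighted graphs.

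\begin{theorem}\label{main}
There is a $2$-generated elementary amenable group $\Gamma$ such that for every network $G$ quasi-isometric to $\Gamma$ the following hold.
\begin{enumerate}[\rm (a)]
\item The Poisson boundary of $G$ is non-atomic. In particular, the bounded harmonic functions on $G$ form a space of infinite dimension.
\item The random walk on $G$ has positive speed almost surely.
\end{enumerate}
\end{theorem}

As far as we know, no amenable group was known to be non-Liouville, or to have positive speed, throughout its quasi-isometry class. The obvious candidates are the lamplighter graphs of Kaimanovich and Vershik. Our second result shows that their bounded harmonic functions, which survive every change of generating set, do not survive a small change of conductances.

\begin{theorem}\label{lamp}
Let $d\ge 3$, let $H$ be a finite connected graph with at least two vertices, and let $\eps>0$. The lamplighter graph $\Z^d\wr H$ has conductances $c(e)\in[1-\eps,1+\eps]$, tending to $1$ as $e$ leaves every finite set of edges, for which it is Liouville.
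\end{theorem}

The group $\Gamma$ can be thought of as a lamplighter group of $\Z$ whose lamps do not commute. It is a limit of virtually free groups, obtained by the scheme with which Olshanskii, Osin and Sapir \cite[Section~3.5]{OOS} constructed amenable lacunary hyperbolic groups. The new ingredient is Lemma~\ref{key}. It says that the relations of each stage can be chosen so long that they erase almost nothing of the direction or the distance of escape, for all random walks of bounded complexity at once.

In the proof of Theorem~\ref{lamp} the lamplighter is pushed towards the origin for as long as he keeps finding unlit lamps. This is a reversible counterpart of the excited random walk of Benjamini and Wilson \cite{BW}, and of Kozma's centrally excited version of it, for which see \cite{BNPS}. We use no results about those walks.

\section{Definitions}

The \emph{random walk} $(Y_s)$ on a network with conductances $c$ moves from $y$ to a neighbour $y'$ with probability proportional to $c(yy')$. We write $\Prob_y$ for its law when $Y_0=y$. It has \emph{positive speed} if $\liminf d(Y_0,Y_s)/s>0$. The \emph{continuous-time walk} crosses each incident edge $e$ at rate $c(e)$. A function $u$ is \emph{harmonic} if $\sum_{y'}c(yy')(u(y')-u(y))=0$ for every vertex $y$.

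A measurable set of trajectories is \emph{invariant} if membership in it is unaffected by deleting the first vertex. The \emph{Poisson boundary} is the $\sigma$-field of invariant events with the measure $\Prob_o$, where $o$ is any vertex. It is \emph{non-atomic} if there are finite partitions into invariant events of arbitrarily small probability. For an invariant event $E$, the function $y\mapsto\Prob_y(E)$ is harmonic, and it converges along the walk to the indicator of $E$. Hence disjoint invariant events of positive probability yield linearly independent bounded harmonic functions.

A map $q$ between the vertex sets of two connected graphs is a \emph{quasi-isometry} if it is Lipschitz and there is a Lipschitz map $q'$ in the opposite direction such that $qq'$ and $q'q$ move points a bounded distance. A finitely generated group is identified with one of its Cayley graphs.

A graph \emph{satisfies} $\mathrm{IS}_D$ if there is $\iota>0$ such that at least $\iota|S|^{1-1/D}$ edges leave every finite vertex set $S$. Cayley graphs of exponential growth satisfy $\mathrm{IS}_D$ for every $D$ \cite{CSC}, and $\mathrm{IS}_D$ is preserved by quasi-isometries between graphs of bounded degree \cite[Section~4]{Woess}. By a theorem of Varopoulos \cite{Var}, \cite[Section~14]{Woess}, on a network satisfying $\mathrm{IS}_D$ we have
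\begin{equation}\label{heat}
\Prob_y(Y_s=y')=O(s^{-D/2}),
\end{equation}
in discrete as well as in continuous time. The implied constant depends only on $D$, $\iota$ and the bounds on the degrees and conductances.

For lamplighter graphs we follow the notation of \cite{Geo}. Fix a vertex $s_0$ of $H$. A \emph{configuration} is a map $C:\Z^d\to V(H)$ with only finitely many \emph{lit} sites, that is, sites $v$ with $C(v)\ne s_0$. The vertices of $\Z^d\wr H$ are the pairs $(C,x)$ of a configuration and a \emph{position} $x\in\Z^d$. A \emph{moving edge} joins $(C,x)$ to $(C,y)$ whenever $x,y$ are adjacent. A \emph{switching edge} joins $(C,x)$ to $(C',x)$ whenever $C,C'$ agree outside $x$ and $C(x)C'(x)\in E(H)$. We write $|x|$ for the Euclidean norm.

\section{Proof of Theorem~\ref{main}}

A \emph{word} will be a word in the letters $a,t,t^{-1}$. Let $\Gamma_1=\langle a,t\mid a^2\rangle$ and $a_i=t^iat^{-i}$. Given a quotient $\Gamma_k$ of $\Gamma_1$, consider its subgroups
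\[
A_k=\langle a_0,\dots,a_{k-1}\rangle,\qquad
A_k^-=\langle a_0,\dots,a_{k-2}\rangle,\qquad
A_k^+=\langle a_1,\dots,a_{k-1}\rangle .
\]
We call $\Gamma_k$ a \emph{$k$th stage} if $A_k$ is finite, $A_k^\pm$ are proper subgroups of $A_k$, and $\Gamma_k$ is the HNN extension of $A_k$ in which $t$ conjugates $A_k^-$ onto $A_k^+$. Thus $\Gamma_1$ is a first stage, with $A_1^\pm$ trivial. We write $|\cdot|_k$ for the word length in $\Gamma_k$. The following is a variant of the construction in \cite{OOS}.

\begin{lemma}\label{stage}
For every $k$th stage $\Gamma_k$ and every finite set $F\subset\Gamma_k$ there is a quotient $\pi:\Gamma_k\to\Gamma_{k+1}$ such that $\Gamma_{k+1}$ is a $(k+1)$st stage and $\pi$ is injective on $F\cup A_k$.
\end{lemma}
\begin{proof}
Let $B$ be the free product of $A_k$ and $A'=tA_kt^{-1}$ amalgamated over $A_k^+$. Both factors are proper subgroups of $B$. Comparing presentations shows that $\Gamma_k$ is also the HNN extension of $B$ in which $t$ conjugates $A_k$ onto $A'$. As $B$ is virtually free, it has a normal subgroup $B_0$ of finite index avoiding any prescribed finite set of non-trivial elements. Since $A_k$ and $A'$ are finite, we can thus arrange that any finite list of true statements of the form $b\neq1$, $b\notin A_k$ or $b\notin A'$ remains true in $B/B_0$. In particular, we can make $A_k$ and $A'$ embed as proper subgroups of $A_{k+1}:=B/B_0$. Let $\Gamma_{k+1}$ be the corresponding HNN extension. By Britton's lemma, the non-triviality of an element of $\Gamma_k$ is witnessed by finitely many statements of the above form, so we can also keep the elements of $F\cup A_k$ distinct.
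\end{proof}

Let $T_k$ be the Bass--Serre tree of a stage $\Gamma_k$. Its vertices are the cosets $gA_k$, and its edges are the cosets $gA_k^-$, the edge $gA_k^-$ joining $gt^{-1}A_k$ to $gA_k$. This tree is locally finite. The \emph{depth} of a vertex is its distance from the root $A_k$. The \emph{height} of $g$, or of $gA_k$, is the exponent sum of $t$ in $g$. Every vertex has a higher and a lower neighbour. The prefixes of a word trace a walk in $T_k$ from the root: the letter $a$ does not move, while a letter $t^{\pm1}$ traverses the edge $xA_k^-$, where $x$ is the higher of the two prefixes ending just before and just after that letter.

In Lemma~\ref{stage} we have $A_{k+1}^-=\pi(A_k)$. Therefore \emph{the image $\pi(v)$ of a vertex $v$ of $T_k$ is an edge of $T_{k+1}$}. This will allow us to pass information from one tree to the next.

A \emph{labelled chain} is a Markov chain on a countable set together with a word, the \emph{label}, for each possible transition. Let $W_s$ be the concatenation of the labels of its first $s$ steps. Given $\pi:\Gamma_k\to\Gamma_{k+1}$ as in Lemma~\ref{stage}, we call the chain \emph{$k$-tame} if it satisfies the following conditions.
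\begin{enumerate}[(T1)]
\item Labels have at most $k$ letters, and non-zero transition probabilities are at least $1/k$.
\item $\Prob_y(W_s=g\text{ in }\Gamma_{k+1})\le ks^{-3}$ for every state $y$, every $g\in\Gamma_{k+1}$ and every $s\geq1$.
\item For every state $y$ and every word $w$ with $j$ letters, some possible trajectory from $y$ with at most $k(j+1)$ steps has a label that equals $wu$ in $\Gamma_k$, where $u$ has at most $k$ letters.
\end{enumerate}
By (T1), (T2) and the Borel--Cantelli lemma, the walks traced by a $k$-tame chain in $T_k$ and $T_{k+1}$ almost surely visit each vertex finitely often. The edges that they traverse an odd number of times then form rays $\xi_k$ and $\xi_{k+1}$ starting at the roots. We write $\xi(n)$ for the vertex of depth $n$ of such a ray $\xi$.

\begin{lemma}\label{key}
Let $\Gamma_k$ be a $k$th stage, $0<\eps<1$ and $n_0\geq1$. There are a quotient $\Gamma_{k+1}$ as in Lemma~\ref{stage}, integers $n\geq n_0$ and $n',m\geq1$, and a map $\varphi$ from $V(T_{k+1})$ to the vertices of depth $n$ of $T_k$, such that every $k$-tame chain, started at any state, satisfies the following.
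\begin{enumerate}[\rm (i)]
\item $\Prob(\xi_k(n)=v)\le\eps$ for every vertex $v$.
\item With probability at least $1-\eps$, we have $\varphi(\xi_{k+1}(j))=\xi_k(n)$ for all $j\geq n'$.
\item With probability at least $1-\eps$, we have $|W_N|_{k+1}\geq|W_N|_k-\eps N$ for all $N$, and $\liminf_N|W_N|_{k+1}/N\geq 1/(2m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=\eps/(16(k+1))$. We will choose integers $n,\ell,m,N_0$ in this order. These, and all other constants in the proof except $n'$, will depend neither on $\Gamma_{k+1}$ nor on the chain. Let $V$ be the set of vertices of $T_k$ with depth in $[n,n+\ell]$. The group $\Gamma_{k+1}$ is then obtained from Lemma~\ref{stage}, where $F$ is a ball about the identity that has radius at least $(k+1)N_0\geq km$ and contains all the cosets in $V$. Being injective on this ball, $\pi$ preserves the lengths of its elements.

Say that step $s$ \emph{meets} a left coset of $A_k$ in $\Gamma_k$, or of $\pi(A_k)$ in $\Gamma_{k+1}$, if one of the prefixes from $W_{s-1}$ to $W_s$ inclusive lies in that coset. A ball of radius $k$ has at most $4^k$ elements. So if step $s$ meets a given coset, then $W_s$ lies in a given set of size at most $4^k|A_k|$. If steps $s<s'$ meet a common coset, then $W_s^{-1}W_{s'}$ lies in a fixed set of size at most $16^k|A_k|$. With $K=16^kk|A_k|$, condition (T2) yields
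\begin{align}
\Prob(\text{step $s$ meets a given coset})&\le Ks^{-3},\label{one}\\
\Prob(\text{steps $s<s'$ meet a common coset})&\le K(s'-s)^{-3}.\label{two}
\end{align}
Choose $n\geq n_0$ such that
\begin{equation}\label{choicen}
K\sum_{r\geq n/k}(r+1)r^{-3}\le\eta .
\end{equation}
No vertex of depth $n$ is met before step $n/k$, so (i) follows from \eqref{one}.

\medskip
\emph{The ray does not zigzag for long.} Call a vertex $v$ of $T_k$ \emph{straight} if $\xi_k$ contains both an edge from $v$ to a higher neighbour and an edge from $v$ to a lower one. We claim that, for large $\ell$, the set $V$ contains a straight vertex with probability at least $1-\eta$.

A \emph{strip} is a component of the subgraph of $T_k$ induced by two consecutive heights. Fix a strip $\Sigma$, and call a time $s$ \emph{close} if $W_sA_k$ is within distance $k$ of $\Sigma$. Suppose that $s$ is close. Every vertex of $\Sigma$ is incident with an edge outside $\Sigma$, and $T_k$ has no leaves. Hence there is a vertex $u$ at distance $k+1$ from $\Sigma$ and at most $2k+1$ from $W_sA_k$, and for every $h>k$ there is a vertex $u'$ at distance $h$ from $u$ which $u$ separates from $\Sigma$. By (T1) and (T3), the chain gets within distance $k$ of $u'$ in a bounded number of steps with probability bounded below, both bounds depending only on $\Gamma_k$, $k$ and $h$. After that, it must meet $u$ before another close time can occur, and this takes at least $(h-k)/k$ steps. By \eqref{one} and the Markov property, we can fix $h$ so that this has probability at most $1/2$. Consequently, the expected number of close times is at most a constant $b$, independent of $\Sigma$.

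If $V$ contains no straight vertex, then $\xi_k(n),\dots,\xi_k(n+\ell)$ lie in one strip. All these vertices are met, and one step meets at most $k+1$ vertices, so this strip has at least $\ell/(k+1)$ close times. Every vertex lies in two strips. If $T_k$ has $M$ vertices of depth $n$, the probability in question is thus at most $2Mb(k+1)/\ell$. We fix $\ell$ so that this is at most $\eta$.

\medskip
\emph{Recovering the direction.} Choose $m$ with $K|V|\sum_{s>m}s^{-3}\le\eta$. Let $\mathcal E$ be the event that $V$ contains a straight vertex, and that no step after the $m$th meets any of the cosets $\pi(v)$ with $v\in V$. Then $\Prob(\mathcal E)\geq1-2\eta$. We claim that on $\mathcal E$,
\begin{equation}\label{parity}
\text{a vertex $v\in V$ is straight if and only if the edge $\pi(v)$ lies on $\xi_{k+1}$.}
\end{equation}
Indeed, a letter $t^{\pm1}$ traverses $\pi(v)$ precisely when its higher prefix $x\in\Gamma_k$ satisfies $\pi(x)\in\pi(v)$. On $\mathcal E$ this can only happen in the first $m$ steps, when $x\in F$, and so it is equivalent to $x\in v$. Thus $\pi(v)$ is traversed as many times as all the edges from $v$ to its lower neighbours together. This number is odd if and only if exactly one of those edges lies on $\xi_k$. As $v$ is not the root, \eqref{parity} follows.

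Let $n'$ exceed the depths of the endvertices of all edges $\pi(v)$, $v\in V$. If the path from the root of $T_{k+1}$ to a vertex $z$ contains such an edge, pick a corresponding $v\in V$ and let $\varphi(z)$ be the vertex of depth $n$ on the path from the root of $T_k$ to $v$. Otherwise define $\varphi(z)$ arbitrarily. Then (ii) follows from \eqref{parity}.

\medskip
\emph{Most times are good.} Call $i\geq0$ \emph{good} if some edge of $T_{k+1}$ is traversed an odd number of times during steps $i+1,\dots,i+m$ and is traversed in no other step. Otherwise call $i$ \emph{bad}. Suppose that $\mathcal E$ holds for the chain restarted at time $i$, and let $v\in V$ be straight for that chain. Then the edge $W_i\pi(v)$ is traversed an odd number of times after time $i$, and only in steps $s'$ with $i+n/k\le s'\le i+m$. By \eqref{two} and \eqref{choicen}, the probability that some step $s\le i$ and some step $s'\geq i+n/k$ meet a common coset is at most $\eta$. Hence
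\begin{equation}\label{bad}
\Prob(i\text{ is bad})\le3\eta
\end{equation}
for every $i$ and every starting state.

Let $\beta_N$ be the number of bad $i<N$. For $r\geq 2m$, define \emph{$r$-good} in the same way as good, but disregarding all steps outside $(i-r,i+r]$. By \eqref{two}, the probability that $i$ is $r$-good but bad is $O(r^{-2})$. Let $J_i$ be the indicator that $i$ is not $r$-good, and let $p_i$ be its conditional expectation given the first $\max(i-r,0)$ steps. Then $p_i\le3\eta$ by \eqref{bad} and the Markov property. As $J_i$ is determined by the first $i+r$ steps, $J_i-p_i$ and $J_{i'}-p_{i'}$ are orthogonal when $i'\geq i+2r$. The second moment of $\sum_{i<N}(J_i-p_i)$ is therefore at most $4rN$, and
\[
\E(\beta_N-3\eta N)_+=O(\sqrt{rN}+Nr^{-2}).
\]
Taking $r=\lceil N^{1/5}\rceil$ gives $\Prob(\beta_N>4\eta N)=O(N^{-2/5})$. We sum this over the powers of $2$ and use the monotonicity of $\beta_N$ to find $N_0$ such that, with probability at least $1-\eta$,
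\begin{equation}\label{density}
\beta_N\le8\eta N\quad\text{for all }N\geq N_0 .
\end{equation}
We also require that $N_0\geq\max(2m,k+2D)$, where $D=\max_{g\in A_k}|g|_k$.

\medskip
\emph{Recovering the distance.} We show that \eqref{density} implies both inequalities in (iii). Fix $N$, and let $e_1,\dots,e_p$ be the edges, in order, of the path in $T_{k+1}$ from the root to $W_NA_{k+1}$. Let $\tau_j$ be the step in which $e_j$ is first traversed, and put $\tau_0=0$ and $\tau_{p+1}=N$. The sequence $(\tau_j)$ is non-decreasing. If $i$ is good and $i+m\le N$, then the edge witnessing this is one of the $e_j$, and so
\begin{equation}\label{witness}
i<\tau_j\le i+m\quad\text{for some }1\le j\le p .
\end{equation}
Each $j$ serves at most $m$ values of $i$. Thus $|W_N|_{k+1}\geq p\geq(N-m-\beta_N)/m$, which gives the second inequality.

For $1\le j\le p$, let $x_j\in\Gamma_k$ be the higher prefix at the first traversal of $e_j$, so that $e_j=\pi(x_jA_k)$. A shortest word representing $W_N$ in $\Gamma_{k+1}$ also has to traverse $e_1,\dots,e_p$ in this order. Hence it has prefixes, in this order, that represent $\pi(z_1),\dots,\pi(z_p)$ for some $z_j\in x_jA_k$. Putting $z_0=1$ and $z_{p+1}=W_N$ we get
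\[
|W_N|_{k+1}=\sum_{j=0}^p|\pi(z_j^{-1}z_{j+1})|_{k+1},
\qquad
|W_N|_k\le\sum_{j=0}^p|z_j^{-1}z_{j+1}|_k .
\]
Let $\gamma_j=\tau_{j+1}-\tau_j$, and note that $|z_j^{-1}z_{j+1}|_k\le k(\gamma_j+1)+2D\le k\gamma_j+N_0$. If $\gamma_j\le N_0$, then $z_j^{-1}z_{j+1}\in F$, and the $j$th terms of the two sums are equal. In particular, $|W_N|_k=|W_N|_{k+1}$ for $N\le N_0$. If $\gamma_j>N_0$, then the $j$th term of the second sum is at most $(k+1)\gamma_j$. In this case there are $\gamma_j-m\geq\gamma_j/2$ times $i$ with $\tau_j\le i<\tau_{j+1}-m$, and all of them are bad by \eqref{witness}. For $N>N_0$ we conclude that
\[
|W_N|_k-|W_N|_{k+1}\le2(k+1)\beta_N\le\eps N. \qedhere
\]
\end{proof}

Our group is obtained by iterating Lemma~\ref{key}.

\begin{proof}[Proof of Theorem~\ref{main}]
Start with $\Gamma_1$, $\eps_1=1/2$ and $n'_0=1$. For $k=1,2,\dots$, apply Lemma~\ref{key} to $\Gamma_k$, $\eps_k$ and $n'_{k-1}$ to obtain $\Gamma_{k+1}$, $n_k$, $n'_k$, $m_k$ and $\varphi_k$, and put $\eps_{k+1}=\min(\eps_k/2,1/(8m_k))$. Then $n_{k+1}\geq n'_k$, and
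\begin{equation}\label{sums}
\sum_{j\geq k}\eps_j\le2\eps_k,\qquad\sum_{j>k}\eps_j\le\frac1{4m_k}.
\end{equation}
Let $\Gamma$ be the direct limit of the $\Gamma_k$. Two words are equal in $\Gamma$ if and only if they are equal in $\Gamma_k$ for all large $k$. In particular, $|w|_k=|w|_\Gamma$ for all large $k$, for each word $w$.

Any finitely many $a_i$, $i\in\Z$, lie in a conjugate of some $A_k$. So the kernel of the height homomorphism $\Gamma\to\Z$ is locally finite, and $\Gamma$ is elementary amenable. Every $A_k$ embeds in $\Gamma$, whence $a_k\notin\langle a_0,\dots,a_{k-1}\rangle$ in $\Gamma$. The $2^j$ words $a^{i_1}t\cdots a^{i_j}t$ with exponents in $\{0,1\}$ therefore represent distinct elements, and $\Gamma$ has exponential growth.

Now let $G$ be a network with a quasi-isometry $q:V(G)\to\Gamma$, and let $o$ be any vertex. After a translation we may assume that $q(o)=1$. For each $g\in\Gamma$ fix a shortest word $w(g)$ representing it, and label the transition $yy'$ of the random walk on $G$ with $w(q(y)^{-1}q(y'))$.

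We check that this chain is $k$-tame for all large $k$. Condition (T1) is clear. Given $Y_0$, the value of $W_s$ in $\Gamma_{k+1}$ determines $q(Y_s)$, which leaves a bounded number of possibilities for $Y_s$. As $G$ satisfies $\mathrm{IS}_6$, condition (T2) follows from \eqref{heat}. For (T3), let $y$ be a vertex and $l_1\cdots l_j$ a word. For $0\le i\le j$ put $g_i=q(y)l_1\cdots l_i$, $y_i=q'(g_i)$ and $u_i=w(g_i^{-1}q(y_i))$. Join $y$ to $y_0$, and each $y_{i-1}$ to $y_i$, by a shortest path. These paths and the words $u_i$ have uniformly bounded length. In $\Gamma$, the labels of the paths equal $u_0$ and $u_{i-1}^{-1}l_iu_i$ respectively. There are only finitely many relations of bounded length, so all these equalities hold in $\Gamma_k$ once $k$ is large, independently of $y$ and of the word. The label of the whole trajectory then equals $l_1\cdots l_ju_j$ in $\Gamma_k$, as required.

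Fix $k$ so large that the chain is $j$-tame for all $j\geq k$.

To prove (a), consider any trajectory $\mathbf y=y_0y_1\dots$ in $G$ that visits each vertex finitely often. The word $w(q(y_0))$ followed by the labels of $\mathbf y$ traces a walk in $T_j$ that visits each vertex finitely often. It thus defines a ray $\xi_j(\mathbf y)$ from the root, which is the ray considered above if $y_0=o$. Deleting $y_0$ from $\mathbf y$ replaces a finite prefix of this infinite word by another one with the same value in $\Gamma$, and hence in $\Gamma_j$ for all large $j$. For those $j$ the ray $\xi_j(\mathbf y)$ is unchanged. For $j>k$ put
\[
\Phi_j(\mathbf y)=\varphi_k\circ\dots\circ\varphi_{j-1}\bigl(\xi_j(\mathbf y)(n_j)\bigr).
\]
Let $\Phi(\mathbf y)$ be the eventual value of this sequence if it is eventually constant, and put $\Phi=\infty$ on all other trajectories. Then $\Phi$ takes finitely many values, and its level sets are invariant events. By (ii) and \eqref{sums}, we have $\Phi=\xi_k(n_k)$ with $\Prob_o$-probability at least $1-2\eps_k$. By (i), every level set of $\Phi$ has probability at most $3\eps_k$. Since $k$ can be taken arbitrarily large, (a) follows.

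To prove (b), note that with probability at least $1-2\eps_k$ the event in (iii) occurs at every stage $j\geq k$. In that case \eqref{sums} gives
\[
|q(Y_N)|_\Gamma=\lim_{j\to\infty}|W_N|_j\geq|W_N|_{k+1}-\frac N{4m_k}
\]
for all $N$, and so $\liminf|q(Y_N)|_\Gamma/N\geq1/(4m_k)$. As $q$ is Lipschitz, the walk has positive speed with probability at least $1-2\eps_k$. Letting $k\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{lamp}}

Let $L=\Z^d\wr H$. In this section all walks run in continuous time and are denoted by $(C_t,X_t)$. The \emph{$c$-walk} is the walk with conductances $c$, and the \emph{free walk} is the one with $c\equiv1$. The \emph{size} of a vertex $(C,x)$ is the maximum of $|x|$ and of the norms of the lit sites. The size of an edge is the larger of the sizes of its endvertices.

Let $\sigma_C(v)$ be $1$ if $v$ is lit in $C$ and $0$ otherwise. For $R\geq2$ let $U(x)=\max(|x|,R)/R$. We define conductances $c_R$ by giving the value $1$ to all switching edges, and the value
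\[
1+\bigl(\sigma_C(x)-\sigma_C(y)\bigr)\bigl(U(x)-U(y)\bigr)
\]
to the moving edge between $(C,x)$ and $(C,y)$. This expression is symmetric in $x,y$, differs from $1$ by at most $1/R$, and equals $1$ if $|x|,|y|\le R$. In unexplored territory the lamp at the current position is more likely to be lit than its neighbours, and this produces an inward drift. The next lemma shows that the drift lasts long enough to bring the lamplighter back.

\begin{lemma}\label{return}
There are $p>0$ and $\rho<\infty$ such that, for all large $R$, the $c_R$-walk started at any vertex of size at most $\sqrt R$ satisfies
\[
\Prob\bigl(|X_t|\le\rho\text{ for some }t\le R^d\bigr)\geq p .
\]
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_d$ be the unit coordinate vectors, and put
\[
D_i(C,x)=2\sigma_C(x)-\sigma_C(x+e_i)-\sigma_C(x-e_i).
\]
Consider first the free walk started with no lit sites. The number of lit sites other than the current position is unchanged by switching, and the generator applied to it equals $\sum_iD_i$. Its expectation at time $\tau$ grows linearly in $\tau$. Indeed, by transience the expected number of sites at which $X$ has spent at least one unit of time grows linearly. Given $X$, each lamp performs a walk on $H$ for the time spent at its site, so each of those sites is lit with probability bounded below. By the symmetry between the coordinates, there is $\kappa>0$ such that
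\begin{equation}\label{fuel}
\E\int_0^\tau D_i(C_t,X_t)\,dt\geq\kappa\tau\qquad\text{for all $i$ and all large $\tau$.}
\end{equation}

We will choose $\delta,\theta\in(0,1)$ and $M\geq4$ in this order, and then let $R$ be large. Put $\tau=\delta R^2$. We claim that if the $c_R$-walk starts at $(C,x)$, where $|x|\geq MR$ and $C$ has at most $\theta R^d$ lit sites, then
\begin{equation}\label{drift}
\E|X_\tau|-|x|\le-\kappa\delta R/4 .
\end{equation}
In the proof of this claim, implied constants depend only on $d$ and $H$. The drift of the position under $c_R$ at a vertex $(C',x')$ is
\[
b(C',x')=\sum_{y\sim x'}(y-x')\bigl(\sigma_{C'}(x')-\sigma_{C'}(y)\bigr)\bigl(U(x')-U(y)\bigr),
\]
and $|b|\le2d/R$. With $\nu=x/|x|$ we have
\[
\nu\cdot b(C',x')=-\frac1R\sum_i\nu_i^2D_i(C',x')+O\Bigl(\frac{|x'-x|+1}{R|x|}\Bigr).
\]
This follows by expanding $U$ if $|x'-x|\le|x|/2$, and is trivial otherwise. Consider the functional $I=\int_0^\tau\nu\cdot b(C_t,X_t)\,dt$ of the trajectory, which satisfies $|I|\le2d\tau/R$. We estimate its expectation under three laws in turn.

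For the free walk started at $x$ with no lit sites, \eqref{fuel} gives $\E I\le(-\kappa+O(\sqrt\delta))\tau/R$.

Next, couple this walk with the free walk started at $(C,x)$, using the same moves, and the same switches at the sites that are unlit in $C$. The two integrands differ only while $X_t$ is within distance $1$ of a lit site of $C$. The Green function of $\Z^d$ at distance $r$ is $O((1+r)^{2-d})$, so the expected time spent in a set of $j$ sites is $O(j^{2/d})$. Hence $\E I$ changes by $O(\theta^{2/d}R)=O(\theta^{2/d}/\delta)\,\tau/R$.

Finally, the relative entropy of the $c_R$-walk on $[0,\tau]$ with respect to the free walk with the same starting vertex is
\[
\E\int_0^\tau\sum_{e\ni(C_t,X_t)}\bigl(c_R(e)\log c_R(e)-c_R(e)+1\bigr)\,dt\le\frac{2d\tau}{R^2}=2d\delta .
\]
By Pinsker's inequality the two laws have total variation distance $O(\sqrt\delta)$, so passing to the $c_R$-walk changes $\E I$ by $O(\sqrt\delta)\,\tau/R$.

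Choosing first $\delta$ and then $\theta$ small, we obtain $\E[\nu\cdot(X_\tau-x)]=\E I\le-\kappa\tau/(2R)$ for the $c_R$-walk. Since the jump rates are bounded and $|b|\le2d/R$, we also have
\begin{equation}\label{second}
\E|X_t-X_0|^2=O(\tau)\qquad(t\le\tau)
\end{equation}
for every starting vertex. The inequality $|x+z|\le|x|+\nu\cdot z+|z|^2/(2|x|)$ now yields \eqref{drift}, once $M$ is large enough.

From now on the walk starts at a vertex of size at most $\sqrt R$, and $T=\theta R^d/(2|V(H)|)$. Initially $O(R^{d/2})$ sites are lit, and the number of switches up to time $T$ is dominated by a Poisson variable of mean $\theta R^d/2$. So with probability $1-o(1)$, as $R\to\infty$, at most $\theta R^d$ sites are lit at all times up to $T$. By \eqref{drift}, \eqref{second} and the Markov property, there is a constant $K_0$ such that
\[
\E|X_{t+\tau}|-\E|X_t|\le R\bigl(-\kappa\delta/4+K_0\,\Prob(|X_t|<MR)+o(1)\bigr)
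\]
uniformly in $t\le T$. The integral of the left-hand side over $[0,T]$ is at least $-\int_0^\tau\E|X_t|\,dt$, which has absolute value $O(R^3)=o(RT)$. Hence there is $\alpha>0$ such that, for all large $R$,
\begin{equation}\label{occupation}
\int_0^T\Prob(|X_t|<MR)\,dt\geq\alpha T .
\end{equation}

It remains to turn this into a visit near the origin. For a constant $\lambda>0$ let
\[
\psi(r)=r^{1-d}e^{1/r-\lambda r/R},\qquad f(x)=\int_{\max(|x|,1)}^\infty\psi(r)\,dr .
\]
At $|x|=r>1$ the Euclidean Laplacian of $f$ equals $(r^{-2}+\lambda/R)\psi(r)$. Suppose that $r\geq3$ and $R\geq\lambda$. Within distance $1$ of $x$, the first derivatives of $f$ are then $O(\psi(r))$ and its fourth derivatives are $O((1/r+\lambda/R)^3\psi(r))$, with constants depending only on $d$. By Taylor's formula, the generator of the $c_R$-walk applied to $f$ is therefore at least
\[
\bigl(r^{-2}+\lambda/R-Kr^{-3}-K(\lambda/R)^3-K/R\bigr)\psi(r),
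\]
whatever the configuration, where $K\geq3$ depends only on $d$. Take $\lambda=K+2$. For large $R$, this expression is at least $\psi(r)/R$ whenever $r\geq K$. Let $S$ be the first time at which $|X_t|<K$. Dynkin's formula and \eqref{occupation} give
\[
\E f(X_{S\wedge T})\geq M^{1-d}e^{-\lambda M}R^{-d}\,T\,\bigl(\alpha-\Prob(S\le T)\bigr).
\]
So either $\Prob(S\le T)\geq\alpha/2$, or $\E f(X_{S\wedge T})$ is bounded below by a positive constant independent of $R$. Since $0\le f(x)\le e\max(|x|,1)^{2-d}$, the lemma follows in both cases.
\end{proof}

We now use the conductances $c_R$ on a sequence of widely separated scales.

\begin{proof}[Proof of Theorem~\ref{lamp}]
The moving edges partition $L$ into copies of $\Z^d$, so $L$ satisfies $\mathrm{IS}_3$. Thus \eqref{heat} holds with $D=3$, uniformly over all conductances in $[1/2,3/2]$. As the jump rates are bounded, the probability of visiting a given finite set after time $t$ therefore tends to $0$ as $t\to\infty$, uniformly over these conductances and over the starting vertex.

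Put $r_1=1$. Given $r_k$, choose $t_k,s_k,R_k,r_{k+1}$ in this order, each exceeding all previously chosen numbers by at least $1$, so that the following hold. Statements about walks on $L$ are required for all conductances in $[1/2,3/2]$.
\begin{enumerate}[(C1)]
\item From any starting vertex, the walk visits a vertex of size at most $r_k$ during $[t_k,\infty)$ with probability at most $2^{-k}$.
\item From any vertex of size at most $k$, the size at time $t_k$ exceeds $s_k$ with probability at most $2^{-k}$.
\item $R_k\geq\max(s_k^2,1/\eps)$, and Lemma~\ref{return} applies to $R_k$. Moreover, two continuous-time simple random walks on $\Z^d$ started at norm at most $s_k$ can be coupled so that, with probability at least $1-2^{-k}$, they meet before either leaves $B_k=\{x:|x|\le R_k-1\}$.
\item From any vertex of size at most $s_k$, the size exceeds $r_{k+1}-1$ before time $R_k^d$ with probability at most $2^{-k}$.
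\end{enumerate}
The coupling in (C3) exists for large $R_k$ because the two walks can be made to meet almost surely: let each pair of coordinates run independently until they agree, and together afterwards.

Let $c^{(k)}$ equal $c_{R_k}$ on the edges of size at most $r_{k+1}$, and $c_{R_j}$ on the edges with size in $(r_j,r_{j+1}]$ for every $j>k$. We will show that $c=c^{(1)}$ has the desired properties. It takes values in $[1-\eps,1+\eps]$, and it tends to $1$ because only finitely many edges have size below a given bound. Note that $c$ and $c^{(k)}$ agree on all edges of size greater than $r_k$.

We first claim that, for every $j$ and every starting vertex, the position of the $c^{(j)}$-walk almost surely spends infinite time at every site. Fix $i$, let $E$ be the event that $|X_t|\le\rho$ for some $t\geq i$, and let $\mathcal F_t$ be the natural filtration. For $k\geq j$ the walk follows the conductances $c_{R_k}$ as long as its size stays in $(r_k,r_{k+1}-1]$. Applying Lemma~\ref{return} at time $t_k$, and using (C1), (C2) and (C4), we see that $\Prob(E\mid\mathcal F_{t_k})\geq p/2$ with probability tending to $1$ as $k\to\infty$. By L\'evy's zero--one law, $\Prob(E)=1$. Thus $|X_t|\le\rho$ at arbitrarily late times. After each such time, the position spends one time unit at a given site within the next two with probability bounded below. The claim follows.

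Next, we couple two $c^{(k)}$-walks started at vertices of size at most $s_k$. While in $B_k$, their positions are simple random walks. By (C3) we can make the positions meet before leaving $B_k$, with probability at least $1-2^{-k}$. At that moment the two configurations agree outside $B_k$. Now observe that the $c^{(k)}$-conductance of a moving edge does not depend on the lamps in $B_k$. If one of its two positions lies in $B_k$, it equals $1$. Otherwise it is determined by the two positions, their two lamps, and the index $j\geq k$ for which $c_{R_j}$ is used; as $R_k<r_{k+1}$, this index is unaffected by the lamps in $B_k$. So from the meeting time on we can let the two walks make the same moves, and the same switches outside $B_k$. At each site of $B_k$ we let the two lamps be switched independently until they agree, and together afterwards. By our claim each of these finitely many pairs of lamps is run for an infinite time, and $H$ is finite and connected. Hence the two walks eventually coincide.

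Finally, let $u$ be $c$-harmonic with $|u|\le1$, and let $z,z'$ be vertices of size at most $k$. Run $c$-walks from $z$ and $z'$ until time $t_k$. From then on, each of them can be made to agree with a $c^{(k)}$-walk until it visits a vertex of size at most $r_k$, and we couple these two $c^{(k)}$-walks as above. By (C1) and (C2), the two $c$-walks eventually coincide with probability at least $1-5\cdot2^{-k}$. Since $u$ is a martingale along each of them, $|u(z)-u(z')|\le10\cdot2^{-k}$. Letting $k\to\infty$ shows that $u$ is constant.
\end{proof}

The group of Theorem~\ref{main} is not finitely presented, for otherwise it would equal one of the non-amenable groups $\Gamma_k$. Our methods leave the following open.

\begin{problem}
Is every finitely presented amenable group quasi-isometric to a Liouville network? Is every finitely generated solvable group?
\end{problem}

Reversibility entered the proof of Theorem~\ref{main} only through \eqref{heat}. The conclusions therefore hold for every nearest-neighbour Markov chain on a bounded degree graph quasi-isometric to $\Gamma$ whose transition probabilities along edges are bounded below and whose $s$-step transition probabilities are uniformly $O(s^{-3})$.

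\end{document}
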